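\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\AP}{\mathrm{AP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\mathbin{\overline\otimes}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
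\newtheorem{prob}[thm]{Problem}

\begin{document}

\title{Wedge algebras that determine\\ their quantum field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cM_s$ be the wedge algebra of the integrable quantum field theory on
two-dimensional Minkowski space with scattering function $s$. We assume that
$s$ is non-constant and almost periodic with $s(0)=-1$. This includes the
elliptic scattering functions. The corresponding theories are interacting
and asymptotically complete, with observables in all sufficiently large
double cones.

We show that the abstract factor $\cM_s$ is a complete invariant of these
theories: an isomorphism $\cM_{\hat s}\to\cM_s$ exists only for $\hat s=s$,
and it preserves the vacuum state up to an inner automorphism. If $s$ is not
periodic, then $\Out(\cM_s)\cong\R\times\Z/2\Z$, and the only half-sided
translations of $\cM_s$ in the full unitary group are the lightlike
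translations. The Poincar\'e group, its $3$-graded Lie semigroup of
endomorphisms and the net of local algebras are then encoded in one algebra
and its vacuum.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cM\subseteq B(\cH)$ be a von Neumann algebra with a cyclic and
separating unit vector $\Omega$, and let $(\Delta,J)$ be the modular objects
of the standard subspace
$V_\cM=\overline{\{x\Omega: x=x^*\in\cM\}}$. We consider the semigroup
\[ S_\cM:=\{g\in \mathrm U(\cH): g\Omega=\Omega,\ g\cM g^{-1}\subseteq\cM\},\]
its unit group $G_\cM$, and the sets
\[ C_\pm(\cM):=\{P=P^*\geq 0: e^{\pm iaP}\in S_\cM\text{ for all }a\geq0\}\]
of generators of {\it half-sided translations}. By the theorems of Borchers
and Wiesbrock (\cite{Bo92,Wi93}), these sets parametrize the half-sided
modular inclusions in $\cM$. Neeb's Structure Theorem (\cite{Ne21}, see also
\cite{Ne22}) shows why units and half-sided translations are the basic data.
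In a finite dimensional Lie group $G$ that contains the modular group and is
normalized by $J$, the Lie wedge of the endomorphism semigroup of $V_\cM$ is
the sum of the Lie algebra of its unit group and two cones of half-sided
translations of $V_\cM$, and it spans a $3$-graded Lie algebra.

In that theory the group $G$ is given in advance. Here we ask whether the
group, and with it a Quantum Field Theory (QFT), can be recovered from $\cM$.
The familiar examples suggest that it cannot. Under the usual phase space and
scaling assumptions, local algebras are isomorphic to the unique injective
factor of type III$_1$, whatever the interaction (\cite{BDF87,Ha87}). Even
the pair $(\cM,\Omega)$ does not single out the translations of a free field:
by second quantization of the examples in \cite[\S5.2]{Ne21} and \cite{Ko25},
the sets $C_\pm(\cM)$ contain many non-commuting operators. Accordingly,
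reconstruction and uniqueness theorems start from the relative position of
several algebras (\cite{Wi93,We11}).

We show that for a natural class of interacting theories one algebra
suffices. A {\it scattering function} is a bounded continuous function $s$ on
the closure of the strip $\cS_\pi=\{\zeta\in\C:0<\operatorname{Im}\zeta<\pi\}$,
holomorphic on $\cS_\pi$, with
\begin{equation}\label{eq:scat}
 \overline{s(\theta)}=s(\theta)^{-1}=s(-\theta)=s(\theta+\pi i)
 \quad\text{for }\theta\in\R .
\end{equation}
Following ideas of Schroer, Lechner associated to $s$ a type III$_1$ factor
$\cM_s$, which is the wedge algebra of a Poincar\'e covariant local net on
$\R^{1,1}$ (\cite{BL04,Le08}). Let $\AP$ be the set of non-constant
scattering functions with $s(0)=-1$ whose restriction to $\R$ is almost
periodic in the sense of Bohr. It contains the elliptic S-matrices of
Mussardo and Penati (\cite{MP00}) and, up to sign, their finite products. For
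$s\in\AP$, the vacuum is cyclic for the algebras of all sufficiently large
double cones, and the theory is asymptotically complete with the factorizing
S-matrix defined by $s$ (\cite{Le08,AL17}; see Remark~\ref{rem:length}).

Our main result is the Rigidity Theorem (Theorem~\ref{thm:rigid}). It asserts
that
\begin{equation}\label{eq:main1}
 \cM_{\hat s}\cong\cM_s\quad\Longleftrightarrow\quad \hat s=s
 \qquad\text{for }s,\hat s\in\AP .
\end{equation}
The isomorphism on the left is merely one of von Neumann algebras. It is not
required to respect a state, a group action or a subalgebra. The theorem also
says that every such isomorphism preserves the vacuum up to an inner
automorphism. For non-periodic $s$, we combine this with the Symmetry Theorem
(Theorem~\ref{thm:sym}) and obtain
\begin{equation}\label{eq:main2}
 \Out(\cM_s)\cong G_{\cM_s}\cong\R\times\Z/2\Z
 \qquad\text{and}\qquad C_\pm(\cM_s)=[0,\infty)\,P_\pm ,
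\end{equation}
where $\R$ is the modular group and $P_\pm$ are the two lightlike momenta. So
the $3$-graded Lie wedge of the Poincar\'e group appears although no Lie
group has been prescribed. Moreover, $\cM_s$ is not isomorphic to the wedge
algebra of any theory with the Bisognano--Wichmann property in three or more
spacetime dimensions (Corollary~\ref{cor:qft}).

The proofs rest on the endomorphisms $\rho_F$ of $\cM_s$ obtained, as in the
work of Longo and Witten (\cite{LW11}), by second quantization of inner
functions $F$ on $\cS_\pi$. Moving an element of $\cM_s$ past a particle of
very large rapidity $t$ applies $\rho_{s(\cdot-t)}$ to it. By almost
periodicity this effect persists for $t\to\infty$, and so it can be read off
from the modular group. This proves the Symmetry Theorem.

To dispense with the vacuum we prove the Divisibility Theorem
(Theorem~\ref{thm:div}): no completely positive map, normal or not, can undo
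the passage of a particle. Given two vacua on the same factor, it follows
that the modular group of one of them cannot produce arbitrarily many
particles of the other from a one-particle vector. A second application
gives the same conclusion for the Connes cocycle of the two vacua. A
deformation argument then shows that they are unitarily conjugate.

The last step follows Popa's proofs of cocycle superrigidity
(\cite{Po07,Po08}), and our deformation is modeled on the one used for free
Araki--Woods factors in \cite{HR11}. The strategy of distinguishing type
III$_1$ factors by first recovering a state is that of Houdayer,
Shlyakhtenko and Vaes (\cite{HSV19}). The closest results we know are
non-isomorphism theorems for $q$-Gaussian and $q$-Araki--Woods factors with
$|q|<1$ (\cite{Ca23,DT25,DY26,Is26}). The use of conjugation by remote field
operators to detect a twist is familiar from that setting
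(cf.\ \cite{Hi03,Ca23}). Those factors and the $\cM_s$ are all twisted
Araki--Woods algebras in the sense of \cite{CL23}, but the twists of
integrable QFT are unitary, so that estimates based on $|q|<1$ do not apply.
The Divisibility Theorem, which rests on the analyticity of $s$, takes their
place. Weak limits of remote operators were used in \cite{LS22} to compute
relative commutants of half-sided modular inclusions, and type III$_1$
factors with prescribed outer automorphism group are constructed as crossed
products in \cite{NV26}. We are not aware of an earlier family of local
quantum field theories whose S-matrices are determined by the isomorphism
class of the wedge algebra.

Section~\ref{sec:2} introduces the models. In Section~\ref{sec:3} we compute
the exchange relations at large boosts and derive the Symmetry Theorem.
Section~\ref{sec:4} contains the Divisibility Theorem and the deformation.
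The Rigidity Theorem, its consequences and examples follow in
Section~\ref{sec:5}, and Section~\ref{sec:6} lists open problems. Two norm
estimates are proved in an appendix.

\subsection*{Notation}
\begin{itemize}
\item Scalar products are linear in the second argument. For a function $F$
on $\R$ we put $F_t:=F(\cdot-t)$, and $e_\lambda(\theta):=e^{i\lambda\theta}$.
Functions are identified with multiplication operators.
\item We fix a free ultrafilter $\cU$ on $\mathbb N$ and write $\cH^\cU$ for
the Hilbert space ultrapower. Bounded operators on $\cH$ act on it
componentwise.
\item We abbreviate (unital) completely positive by (u)cp. Such maps are
never assumed to be normal. A bounded sequence of cp maps into a von Neumann
algebra has a {\it limit point} with respect to pointwise $\sigma$-weak
convergence.
\item If $E$ is ucp and both $\beta$ and $\gamma=E\circ\beta$ are unital
$*$-homomorphisms, then $E(\beta(x)y\beta(z))=\gamma(x)E(y)\gamma(z)$. We
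refer to this as the {\it multiplicative domain property}.
\end{itemize}

\section{Models with almost periodic scattering function}\label{sec:2}

This section collects what we need about a fixed $s\in\AP$. In
Subsection~\ref{subsec:2.1} we attach a positive number to $s$ that will
serve to count particles. Subsection~\ref{subsec:2.2} recalls the wedge
algebra, and Subsection~\ref{subsec:2.3} introduces its endomorphisms
$\rho_F$.

\subsection{The mean motion}\label{subsec:2.1}

Almost periodicity means that the uniform closure $\Sigma_1$ of
$\{s_t:t\in\R\}$ is compact. Translations act isometrically on $\Sigma_1$.
Hence every orbit is dense, and every $f\in\Sigma_1$ is a limit of $s_{t_n}$
for suitable $t_n\to\infty$, and also for suitable $t_n\to-\infty$. Let
$\Sigma_k$ be the compact set of products of $k$ elements of $\Sigma_1$, with
$\Sigma_0=\{1\}$. By the maximum principle, each $F\in\Sigma_k$ extends
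continuously to $\overline{\cS_\pi}$ and holomorphically to $\cS_\pi$, with
\[ |F|\leq1\ \text{ on }\cS_\pi,\qquad |F(\theta)|=1,\qquad
   F(\theta+\pi i)=\overline{F(\theta)}\quad(\theta\in\R).\]
By reflection, $F$ is holomorphic near $\R$. For a function $F=e^{i\delta}$
with continuous $\delta\colon\R\to\R$, its {\it mean motion} is
$\nu(F):=\lim_{\theta\to\infty}\delta(\theta)/\theta$, if this limit exists.

\begin{lem}\label{lem:mean}
The function $s$ extends to a bounded holomorphic function on a strip
$-\kappa<\operatorname{Im}\zeta<\pi+\kappa$ with $\kappa>0$. Further,
$\nu(s)>0$, and $\nu(F)=k\nu(s)$ for $F\in\Sigma_k$.
\end{lem}

\begin{proof}
As the Poisson integral of bounded uniformly continuous boundary values, $s$
approaches these values uniformly. Thus $|s|\geq\frac12$ within some distance
$\kappa$ of the boundary, and Schwarz reflection gives the extension. Write
$s=e^{i\delta}$ on $\R$. All derivatives of $s$ are bounded, so $s'$ is a
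uniform limit of difference quotients and $\delta'=-is'\overline s$ is almost
periodic. The Cauchy--Riemann equations and $|s|\leq1$ on $\cS_\pi$ give
$\delta'\geq0$. Since $\delta'\neq0$, its mean value $\nu(s)$ is positive.
Finally, $\nu$ is additive on products, invariant under translations, and
takes the same value on two functions at uniform distance less than $2$.
\end{proof}

\subsection{The wedge algebra}\label{subsec:2.2}

Our reference for this subsection is \cite[\S3]{BL04}. Let
$\cH=\bigoplus_{n\geq0}\cH_n$, where $\cH_0=\C\Omega$ and
$\cH_n\subseteq L^2(\R^n)$ consists of the functions with
\begin{equation}\label{eq:symm}
 \Psi(\ldots,\theta_{j+1},\theta_j,\ldots)
 =s(\theta_j-\theta_{j+1})\Psi(\ldots,\theta_j,\theta_{j+1},\ldots).
\end{equation}
We write $\Pi_n$ for the projection of $L^2(\R^n)$ onto $\cH_n$ and $N$ for
the number operator. On vectors of finite particle number we define
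\[ \mu:=\tbinom{k+l}{k}^{1/2}\,\Pi_{k+l}\colon\cH_k\otimes\cH_l\to\cH_{k+l},
 \qquad z^\dagger(h)\xi:=\mu(h\otimes\xi)\quad(h\in\cH_1=L^2(\R)).\]
Then $\mu$ maps $z^\dagger(h_1)\cdots z^\dagger(h_k)\Omega\otimes\xi$ to
$z^\dagger(h_1)\cdots z^\dagger(h_k)\xi$. The adjoint $z(h)$ of
$z^\dagger(h)$ is antilinear in $h$. The kernels of these operators satisfy
the Zamolodchikov--Faddeev relations
\begin{equation}\label{eq:zf}
 z^\dagger(\eta)z^\dagger(\theta)=s(\eta-\theta)z^\dagger(\theta)z^\dagger(\eta),
 \qquad
 z(\eta)z^\dagger(\theta)=s(\theta-\eta)z^\dagger(\theta)z(\eta)
 +\delta_0(\eta-\theta).
\end{equation}

For $h$ in the Hardy space $H^2(\cS_\pi)$ we put
$h^\sharp(\theta):=\overline{h(\theta+\pi i)}$ and
$\phi(h):=z^\dagger(h)+z(h^\sharp)$. The space $V:=\{h:h^\sharp=h\}$ is a
standard subspace of $\cH_1$. For $h\in V$, the operator $\phi(h)$ is
essentially selfadjoint on the vectors of finite particle number, and
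$h\mapsto e^{i\phi(h)}$ is strongly continuous. The {\it wedge algebra} is
\[ \cM=\cM_s:=\{e^{i\phi(h)}:h\in V\}''.\]
It is a factor of type III$_1$ for which $\Omega$ is cyclic and separating.
By \cite[Prop.~3.1]{BL04}, $U_t:=\Delta^{it/2\pi}$ and $J$ are given by
\[ (U_t\Psi)(\theta_1,\ldots,\theta_n)=\Psi(\theta_1-t,\ldots,\theta_n-t),
 \qquad (J\Psi)(\theta_1,\ldots,\theta_n)=\overline{\Psi(\theta_n,\ldots,\theta_1)}.\]
In particular, $V_\cM\cap\cH_1=V$. We put
$\omega:=\langle\Omega,\cdot\,\Omega\rangle$ and $\sigma_t:=\Ad U_t$. For
$|t|\to\infty$, the operators $U_t$ converge weakly to the projection onto
$\C\Omega$. Testing on $\cM'\Omega$, we obtain the {\it mixing property}
\begin{equation}\label{eq:mix}
 \sigma_t(x)\to\omega(x)\one\quad\text{weakly for }|t|\to\infty,\ x\in\cM,
\end{equation}
and the same holds on $\cM'$. Hence the centralizer of $\omega$ is trivial.

Let $P_\pm$ be multiplication by $\sum_je^{\pm\theta_j}$. For a mass $m>0$,
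the translations by $(a,-a)$ and $(-a,-a)$ are represented by $e^{iamP_+}$
and $e^{-iamP_-}$. They belong to $S_\cM$ for $a\geq0$, and $\cM$ is assigned
to the left wedge $\{x_1<-|x_0|\}$. The double cone algebras are
intersections of translates of $\cM$ and $\cM'$.

\subsection{Bounded fields and Longo--Witten endomorphisms}\label{subsec:2.3}

We use the norm $\|h\|_{1,2}:=\sum_{j\in\Z}\|h\,1_{[j,j+1]}\|_2$, which
translations change at most by a factor $2$. The condition $s(0)=-1$ implies
that
\begin{equation}\label{eq:bound}
 \|z^\dagger(h)\|\leq C\|h\|_{1,2}
\end{equation}
for a constant $C$ depending only on $s$ (Lemma~\ref{lem:bound}). Put
\[ \cD:=\{h\in H^2(\cS_\pi):\|h\|_{1,2}+\|h^\sharp\|_{1,2}<\infty\},\]
and let $\cB$ be the unital $C^*$-algebra generated by the bounded operators
$\phi(h)$, $h\in\cD$. Polynomials in these operators are called {\it field
polynomials}. Multiplication by $\exp(-\eps(\theta-\pi i/2)^2)$ shows that
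$\cD\cap V$ is dense in $V$, so that $\cB''=\cM$.

For $F\in\Sigma_k$, let $\Gamma(F)$ be the unitary operator of multiplication
by $F(\theta_1)\cdots F(\theta_n)$ on $\cH_n$, and put
$\rho_F:=\Ad\Gamma(F)$. From $(Fh)^\sharp=Fh^\sharp$ we get
$\rho_F(\phi(h))=\phi(Fh)$. Thus $\rho_F$ is an endomorphism of $\cB$ and of
$\cM$, with
\[ \rho_F\rho_G=\rho_{FG},\qquad\omega\circ\rho_F=\omega,\qquad
   \sigma_t\rho_F\sigma_{-t}=\rho_{F_t}.\]
The map $F\mapsto\rho_F(x)$ is strongly continuous for $x\in\cM$. By
\eqref{eq:bound}, it is norm continuous for $x\in\cB$.

\section{Exchange relations at large boosts}\label{sec:3}

We now study how $\cM$ commutes with elements that have been moved far away
by the modular group. The answer is a unitary operator on $\cH\otimes\cH$
that is determined by the pair $(\cM,\Omega)$ (Subsection~\ref{subsec:3.1}).
In Subsection~\ref{subsec:3.2} we extract from it the one-particle space, the
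scattering function and the rapidity.

\subsection{The exchange operator}\label{subsec:3.1}

For $f\in\Sigma_1$, let $R_f$ be the unitary operator on $\cH\otimes\cH$
that multiplies a function $\Xi(\theta,\eta)$ in $\cH_k\otimes\cH_l$ by
$\prod_{i\leq k,\,j\leq l}f(\eta_j-\theta_i)$. Then
\begin{equation}\label{eq:Rcov}
 (U_{-t}\otimes\one)R_f(U_t\otimes\one)=R_{f_t},
\end{equation}
and $R_f$ commutes with $U_t\otimes U_t$. For $x\in\cM$ we put
$\pi_f(x):=R_f(\one\otimes x)R_f^*$. If we view the elements of
$\cH_k\otimes\cH$ as $\cH$-valued functions of $\theta\in\R^k$, then
\begin{equation}\label{eq:pi}
 (\pi_f(x)\Xi)(\theta)=\rho_{f_{\theta_1}\cdots f_{\theta_k}}(x)\,\Xi(\theta).
\end{equation}
In particular, $\pi_f(\cM)\subseteq B(\cH)\vt\cM$. Commuting $z^\dagger(h)$
or $z(h)$ through the creation operators of the first factor by means of
\eqref{eq:zf}, we find
\begin{equation}\label{eq:mu}
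\begin{aligned}
 z^\dagger(h)\mu&=\mu\,(z^\dagger(h)\otimes\one)
   =\mu\, R_s(\one\otimes z^\dagger(h))R_s^*,\\
 z(h)\mu&=\mu\,(z(h)\otimes\one)+\mu\, R_s(\one\otimes z(h))R_s^*.
\end{aligned}
\end{equation}

\begin{prop}\label{prop:exch}
Suppose that $|t_n|\to\infty$ and $s_{t_n}\to f$. Then
\[ X(a\Omega\otimes\xi):=(\sigma_{t_n}(a)\xi)_n\qquad(a\in\cM,\ \xi\in\cH)\]
defines an isometry $X\colon\cH\otimes\cH\to\cH^\cU$ with
\[ xX=X\pi_f(x)\quad\text{and}\quad x'X=X(\one\otimes x')
 \qquad\text{for }x\in\cM,\ x'\in\cM'.\]
In particular, for $a,b,x\in\cM$ and $\xi\in\cH$,
\begin{equation}\label{eq:otoc}
 \lim_\cU\,\langle\sigma_{t_n}(b)\xi,\,x\,\sigma_{t_n}(a)\Omega\rangle
 =\langle b\Omega\otimes\xi,\,R_f(a\Omega\otimes x\Omega)\rangle .
\end{equation}
\end{prop}

\begin{proof}
That $X$ is isometric follows from \eqref{eq:mix}, and the relation for $x'$
is immediate. Put $X_n:=\mu(U_{t_n}\otimes\one)$. For $h\in\cD$,
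\eqref{eq:Rcov} and \eqref{eq:mu} yield
\begin{align*}
 \sigma_{t_n}(\phi(h))X_n-X_n(\phi(h)\otimes\one)
  &=X_nR_{s_{t_n}}(\one\otimes z(U_{t_n}h^\sharp))R_{s_{t_n}}^*,\\
 \phi(h)X_n-X_n\pi_{s_{t_n}}(\phi(h))
  &=X_n(z(U_{-t_n}h^\sharp)\otimes\one).
\end{align*}
On each $\cH_k\otimes\cH_l$, the right hand sides are uniformly bounded. They
tend to $0$ strongly there, because on a compactly supported function only
the restriction of $U_{\pm t_n}h^\sharp$ to a fixed compact set contributes.

Since $X_n(\Omega\otimes\xi)=\xi$, the first identity shows that
$X\Xi=(X_n\Xi)_n$ for $\Xi=a\Omega\otimes\xi$, where $a$ is a field
polynomial and $\xi$ has finite particle number. Field polynomials of degree
at most $k$ produce from $\Omega$ a dense subspace of
$\cH_0\oplus\cdots\oplus\cH_k$. Therefore $X\Xi=(X_n\Xi)_n$ for all $\Xi$ of
finite particle number. The second identity now gives $xX=X\pi_f(x)$ for
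$x\in\cB$. By \eqref{eq:mix}, we have for all $x\in\cM$
\[ \|xX(a\Omega\otimes x'\Omega)\|\leq\|x'\|\,\|a\Omega\|\,\|x\Omega\|.\]
Hence the relation extends to $\cM$ by Kaplansky's Density Theorem. Applying
it to $a\Omega\otimes\Omega$, which $R_f$ fixes, we obtain \eqref{eq:otoc}.
\end{proof}

\begin{cor}\label{cor:irr}
For $G\in\Sigma_l$ and $l\geq0$, we have $\rho_G(\cM)'\cap\cM=\C\one$.
\end{cor}

\begin{proof}
Choose $t_n\to\infty$ with $s_{t_n}\to s$. Then $G_{t_n}\to G$, since
$\|G_t-G\|_\infty\leq l\|s_t-s\|_\infty$. Let $0\neq h\in\cD$ and
$a:=\phi(Gh)$. By \eqref{eq:bound}, the distance from
$\sigma_{t_n}(a)=\phi(G_{t_n}h_{t_n})$ to $\rho_G(\cM)$ tends to $0$. For
$x\in\rho_G(\cM)'\cap\cM$ it follows that
$xX(a\Omega\otimes\Omega)=X(a\Omega\otimes x\Omega)$, which means that $R_s$
fixes $Gh\otimes x\Omega$. On $\cH_1\otimes\cH_n$ with $n\geq1$, the operator
$R_s$ is multiplication by a non-constant real analytic function, so it has
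no non-zero fixed vector. Thus $x\Omega\in\C\Omega$.
\end{proof}

\subsection{Units and half-sided translations}\label{subsec:3.2}

Objects associated to a second function $\hat s\in\AP$ are marked by a hat.
We write $c_\lambda$ for the Bohr--Fourier coefficient of $s$, that is, the
mean value of $e_{-\lambda}s$. These coefficients determine $s$. If $s$ is
not periodic, then $\{\lambda:c_\lambda\neq0\}$ lies in no proper closed
subgroup of $\R$.

\begin{lem}\label{lem:one}
Let $W_1,W_2\colon\cH\to\hat\cH$ be unitary operators with
$(W_1\otimes W_2)R_{s_t}=\hat R_{\hat s_t}(W_1\otimes W_2)$ for all
$t\in\R$. Then both map $\cH_1$ onto $\hat\cH_1$, and on
$L^2(\R)\otimes L^2(\R)$ we have
\begin{equation}\label{eq:bohr}
 c_\lambda\,W_1e_{-\lambda}W_1^*\otimes W_2e_\lambda W_2^*
 =\hat c_\lambda\,e_{-\lambda}\otimes e_\lambda\qquad\text{for }\lambda\in\R .
\end{equation}
\end{lem}

\begin{proof}
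Write $s=e^{i\delta}$. As $\delta''$ is bounded, we have for $u,\lambda\in\R$
\[ \sum_{j=1}^{n^2}\Big(\delta\big(u-\tfrac jn+\tfrac\lambda{n^2}\big)
   -\delta\big(u-\tfrac jn\big)\Big)
 =\frac\lambda n\int_0^n\delta'(u-t)\,dt+O(1/n)\longrightarrow\lambda\nu(s).\]
By dominated convergence,
\[ \prod_{j=1}^{n^2}R_{s_{j/n-\lambda/n^2}}R_{s_{j/n}}^*
   \longrightarrow e^{i\lambda\nu(s)N\otimes N}\quad\text{strongly}.\]
Therefore $W_1\otimes W_2$ intertwines $\nu(s)N\otimes N$ with
$\nu(\hat s)\hat N\otimes\hat N$. By Lemma~\ref{lem:mean}, the eigenspaces
for the least positive eigenvalues are $\cH_1\otimes\cH_1$ and
$\hat\cH_1\otimes\hat\cH_1$. This proves the first assertion. On
$\cH_1\otimes\cH_1$, the operator $R_{s_t}$ is multiplication by
$s(\eta-\theta-t)$. The mean value of $t\mapsto e^{i\lambda t}R_{s_t}$ there
is $c_\lambda e_{-\lambda}\otimes e_\lambda$, and \eqref{eq:bohr} follows.
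\end{proof}

\begin{thm}[Symmetry Theorem]\label{thm:sym}
Let $s,\hat s\in\AP$.
\begin{itemize}
\item[\rm(a)] If there is an isomorphism $\Theta\colon\cM_s\to\cM_{\hat s}$
with $\hat\omega\circ\Theta=\omega$, then $\hat s=s$.
\item[\rm(b)] If $s$ is not periodic, then
$G_{\cM_s}=\{U_t(\pm1)^N:t\in\R\}$.
\item[\rm(c)] If $s$ is not periodic, then $C_\pm(\cM_s)=[0,\infty)P_\pm$.
\end{itemize}
\end{thm}

\begin{proof}
(a) The unitary operator $W\colon x\Omega\mapsto\Theta(x)\hat\Omega$
intertwines the modular objects. The pair $(s,\hat s)$ is almost periodic, so
there are $t_n\to\infty$ with $s_{t_n}\to s$ and $\hat s_{t_n}\to\hat s$. By
\eqref{eq:otoc}, $W\otimes W$ intertwines $R_s$ with $\hat R_{\hat s}$. In
view of \eqref{eq:Rcov}, Lemma~\ref{lem:one} applies with $W_1=W_2=W$. If
$c_\lambda=0$, then $\hat c_\lambda=0$. If $c_\lambda\neq0$, then
\eqref{eq:bohr} forces $We_\lambda W^*=\chi e_\lambda$ for some $\chi\in\T$.
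Taking adjoints gives $We_{-\lambda}W^*=\overline\chi e_{-\lambda}$, and
hence $c_\lambda=\hat c_\lambda$. We conclude that $\hat s=s$.

For the remaining parts, note that an element $g\in S_\cM$ is determined by
$g|_{\cH_1}$. Indeed, for $h\in\cD$, the operator $g\phi(h)g^{-1}$ is the
unique element of $\cM$ that maps $\Omega$ to $gh$.

(b) Let $W\in G_\cM$. By the proof of (a), $W$ preserves $\cH_1$, and the
closed subgroup $\{\lambda:We_\lambda W^*\in\T e_\lambda\}$ contains all
$\lambda$ with $c_\lambda\neq0$. So it equals $\R$, and there is a $t\in\R$
with $We_\lambda W^*=e^{-i\lambda t}e_\lambda=U_te_\lambda U_{-t}$ for all
$\lambda$. On $\cH_1$, the operator $U_{-t}W$ commutes with all $e_\lambda$,
all translations and complex conjugation. It therefore equals $\pm\one$
there, and $W=U_t(\pm1)^N$. The other inclusion is clear.

(c) Let $P\in C_\pm(\cM)$. Borchers' Theorem (\cite{Bo92}) asserts that
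$U_tPU_{-t}=e^{\mp t}P$. Fix $r\geq0$, put $T:=e^{\pm irP}$, and choose
$t_n\to\mp\infty$ with $s_{t_n}\to s$. Then $T_n:=U_{-t_n}TU_{t_n}\in S_\cM$
converges strongly to $\one$. For $a\in\cM$, the bounded sequence
$\sigma_{t_n}(T_naT_n^*-a)$ in $\cM$ tends to $0$ on $\Omega$, hence strongly.
Since $T\sigma_{t_n}(a)=\sigma_{t_n}(T_naT_n^*)T$, the isometry of
Proposition~\ref{prop:exch} satisfies $TX=X(\one\otimes T)$. For $x\in\cM$ we
thus get
\[ X(\one\otimes T)R_s(a\Omega\otimes x\Omega)
  =TxX(a\Omega\otimes\Omega)=(TxT^*)X(a\Omega\otimes\Omega)
  =XR_s(a\Omega\otimes Tx\Omega).\]
So $\one\otimes T$ commutes with $R_s$ and, by \eqref{eq:Rcov}, with every
$R_{s_t}$. Lemma~\ref{lem:one} shows that $T\cH_1=\cH_1$ and that $T$
commutes there with $e_\lambda$ whenever $c_\lambda\neq0$, hence for all
$\lambda$. As $r$ was arbitrary, $P$ acts on $\cH_1$ as multiplication by a
function $p\geq0$. The relation $p_t=e^{\mp t}p$ gives
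$p(\theta)=ce^{\pm\theta}$ with $c\geq0$. Now $e^{\pm irP}$ and
$e^{\pm ircP_\pm}$ lie in $S_\cM$ and agree on $\cH_1$, so that $P=cP_\pm$.
\end{proof}

\section{Completely positive intertwiners}\label{sec:4}

Without the vacuum, the exchange operator is no longer available. We replace
it by a comparison of the endomorphisms $\rho_F$ that does not refer to a
state. In Subsection~\ref{subsec:4.1} we show that this comparison detects
the number of factors of $F$. Subsection~\ref{subsec:4.2} relates it to the
particle number in $\cH$.

\subsection{The Divisibility Theorem}\label{subsec:4.1}

The analytic input is a norm version of the exchange relation, proved in
Lemma~\ref{lem:norm}. There is a sequence $h^m\in\cD$ with $\|h^m\|_2\to1$
and $\sup_m(\|h^m\|_{1,2}+\|(h^m)^\sharp\|_{1,2})<\infty$ such that, for all
$a\in\cB$, $k\geq0$ and $F\in\Sigma_k$,
\begin{equation}\label{eq:norm}
 \lim_{m\to\infty}\limsup_{t\to\infty}
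 \big\|a\,\phi(Fh^m_t)-\phi(Fh^m_t)\,\rho_{s_t}(a)\big\|=0 .
\end{equation}
Since this holds in norm, it is preserved by maps that are not normal.

\begin{prop}\label{prop:div}
Let $F\in\Sigma_k$ and $G\in\Sigma_l$. If there is a ucp map
$E\colon\cB\to\cM$ with $E\circ\rho_F=\rho_G$ on $\cB$, then $k\leq l$.
\end{prop}

\begin{proof}
{\bf Step 1:} We claim that $\omega\circ E\circ\rho_f=\omega\circ E$ for
$f\in\Sigma_1$. Choose $t_n\to\infty$ such that $s_{t_n}\to f$ and
$G_{-t_n}$ converges to some $K\in\Sigma_l$. Fix $a\in\cB$ and $m$, and put
\[ u_n:=\phi(Fh^m_{t_n}),\qquad v_n:=\phi(Gh^m_{t_n}),\qquad v:=\phi(Kh^m).\]
Then $\|v_n-\sigma_{t_n}(v)\|\to0$ and $\|\rho_{s_{t_n}}(a)-\rho_f(a)\|\to0$.
The multiplicative domain property and \eqref{eq:mix} give
\begin{align*}
 \omega\big(E\big(u_n^*(au_n-u_n\rho_{s_{t_n}}(a))\big)\big)
 &=\omega(v_n^*E(a)v_n)-\omega\big(v_n^*v_nE(\rho_{s_{t_n}}(a))\big)\\
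 &\longrightarrow\|h^m\|_2^2\,\big(\omega(E(a))-\omega(E(\rho_f(a)))\big).
\end{align*}
The norms $\|u_n\|$ are bounded uniformly in $n$ and $m$. By \eqref{eq:norm},
the last expression therefore tends to $0$ for $m\to\infty$, as claimed.

\noindent{\bf Step 2:} As $F$ is a product of elements of $\Sigma_1$, Step~1
yields
\[ \omega\circ E=\omega\circ E\circ\rho_F=\omega\circ\rho_G=\omega .\]
By the Schwarz inequality for $E$, the map $a\Omega\mapsto E(a)\Omega$ extends
to a contraction $T$ of $\cH$. It satisfies $T\Gamma(F)=\Gamma(G)$, so on
$\cH_1$ it is multiplication by $H:=G/F$. For $h\in\cD\cap V$, the operator
$E(\phi(h))$ is selfadjoint. Hence $Hh\in V_\cM\cap\cH_1=V$, and by density
$HV\subseteq V$.

\noindent{\bf Step 3:} The function $g(\zeta):=\exp(-(\zeta-\pi i/2)^2)$ lies
in $V$ and has no zeros. By Step~2, $H^ng\in V$ for all $n\geq1$. For $n=1$
this shows that the meromorphic function $G/F$ is holomorphic on $\cS_\pi$.
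The Hardy norm of $H^ng$ is independent of $n$, and point evaluations on
$H^2(\cS_\pi)$ are continuous. Thus $|H|\leq1$ on $\cS_\pi$. As in
Lemma~\ref{lem:mean}, the argument of $H$ is non-decreasing on $\R$, and we
obtain $0\leq\nu(H)=(l-k)\nu(s)$.
\end{proof}

We need a version of this result in which $F$ varies.

\begin{defn}
(a) For $k\geq1$, put $\cN_k:=L^\infty(\R^k)\vt\cM$ and define
\[ \rho^{(k)}\colon\cM\to\cN_k,\qquad
   \rho^{(k)}(x)(\theta):=\rho_{s_{\theta_1}\cdots s_{\theta_k}}(x).\]
(b) Let $\beta\colon\cM\to\mathcal P$ and $\gamma\colon\cM\to\mathcal Q$ be
unital normal $*$-homomorphisms of von Neumann algebras. An {\it intertwiner
from $\beta$ to $\gamma$} is a cp map $E\colon\mathcal P\to\mathcal Q$ with
\[ E(\beta(x)y)=\gamma(x)E(y)\qquad\text{for }x\in\cM,\ y\in\mathcal P .\]
\end{defn}

Taking adjoints gives $E(y\beta(x))=E(y)\gamma(x)$. So $E$ maps elements
commuting with $\beta(\cM)$ to elements commuting with $\gamma(\cM)$. A ucp
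map $E$ is an intertwiner if and only if $E\circ\beta=\gamma$.

\begin{thm}[Divisibility Theorem]\label{thm:div}
If $G\in\Sigma_l$ and $0\leq l<k$, then every intertwiner from $\rho^{(k)}$
to $\rho_G$ is zero.
\end{thm}

\begin{proof}
Let $E\neq0$ be an intertwiner. For measurable $A\subseteq\R^k$,
Corollary~\ref{cor:irr} gives $E(1_A\otimes\one)=\mathsf m(A)\one$, where
$\mathsf m$ is a non-zero finitely additive positive measure. As $\Sigma_k$
is compact, we find sets $A_n$ with $\mathsf m(A_n)>0$ and functions
$F^{(n)}\in\Sigma_k$ such that
$\|s_{\theta_1}\cdots s_{\theta_k}-F^{(n)}\|_\infty\leq1/n$ for
$\theta\in A_n$. Passing to a subsequence, we may assume that $F^{(n)}\to F$.
The ucp maps
\[ E_n\colon\cN_k\to\cM,\qquad
   E_n(y):=\mathsf m(A_n)^{-1}E((1_{A_n}\otimes\one)y)\]
satisfy $E_n\circ\rho^{(k)}=\rho_G$. For $a\in\cB$, the norm continuity of
$K\mapsto\rho_K(a)$ implies that
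$\|E_n(\one\otimes\rho_F(a))-\rho_G(a)\|\to0$. A limit point of the maps
$a\mapsto E_n(\one\otimes a)$ now contradicts Proposition~\ref{prop:div}.
\end{proof}

\subsection{The double of the wedge algebra}\label{subsec:4.2}

We repeat the construction of the Fock space with particles of two colors.
Wave functions are defined on $(\R\times\{1,2\})^n$, and the exchange of two
neighboring arguments produces the factor in \eqref{eq:symm}, whatever their
colors. Such a function is determined by its values on the configurations in
which the arguments of color $2$ come first. Hence the analog of $\mu$, with
color $2$ in the first factor and color $1$ in the second, identifies this
Fock space unitarily with $\tilde\cH:=\cH\otimes\cH$. As in \eqref{eq:mu},
the creation operators of color $1$ and $2$ become
$R_s(\one\otimes z^\dagger(h))R_s^*$ and $z^\dagger(h)\otimes\one$. With
$\pi:=\pi_s$, the fields of both colors therefore generate
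\[ \tilde\cM:=\big(\pi(\cM)\cup(\cM\otimes\one)\big)''\subseteq B(\cH)\vt\cM .\]
Twisted tensor products of this kind appear in \cite{Ta14}.

We identify $\cH$ with the subspace $\Omega\otimes\cH$, on which $\pi(x)$
acts as $x$. We put $\tilde U_t:=U_t\otimes U_t$ and
$\tilde\sigma_t:=\Ad\tilde U_t$, so that
$\tilde\sigma_t\circ\pi=\pi\circ\sigma_t$. Let $O_\eps$ be the second
quantization of the rotation of the two colors by the angle $\eps$. This
continuous unitary one-parameter group fixes $\Omega$ and commutes with
$\tilde U$. The automorphisms $\alpha_\eps:=\Ad O_\eps$ rotate the fields, so
they preserve $\tilde\cM$, and
\[ \alpha_{\pi/2}(\pi(x))=x\otimes\one\qquad\text{for }x\in\cM .\]
Let $Q_k$ be the projection onto the states with at least $k$ particles of
color $2$. For $\xi=\sum_n\xi_n\in\cH$ with $\xi_n\in\cH_n$, we have
\begin{equation}\label{eq:binom}
\begin{aligned}
 \langle\xi,O_\eps\xi\rangle&=\sum_n(\cos\eps)^n\|\xi_n\|^2,\\
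 \|Q_kO_\eps\xi\|^2&=\sum_n\sum_{j=k}^n\binom nj(\sin\eps)^{2j}(\cos\eps)^{2n-2j}\,\|\xi_n\|^2 .
\end{aligned}
\end{equation}

\begin{lem}\label{lem:double}
We have $\one\otimes\cM'\subseteq\tilde\cM'$. Compression to $\cH$ maps
$\tilde\cM$ into $\cM$ and $\tilde\cM'$ into $\cM'$. Every vector of $\cH$
that is cyclic for $\cM'$ is separating for $\tilde\cM$.
\end{lem}

\begin{proof}
The first assertion follows from $\tilde\cM\subseteq B(\cH)\vt\cM$. The second
holds because $\one\otimes\cM'$ and $\pi(\cM)$ leave $\cH$ invariant. If
$\xi$ is cyclic for $\cM'$, then the closure of $\tilde\cM'\xi$ contains
$\Omega$. It then contains the closure of
$\alpha_{\pi/2}(\one\otimes\cM')\Omega$, which is $\cH\otimes\Omega$.
Applying $\one\otimes\cM'$ once more, we see that it equals $\tilde\cH$.
\end{proof}

\begin{lem}\label{lem:inter}
Let $\cK$ be a Hilbert space and $\gamma\colon\cM\to B(\cK)\vt\cM$ a unital
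normal $*$-homomorphism. Let $Z_n$ be isometries from $\cK\otimes\cH$ into
$\tilde\cH$, or into $\tilde\cH^\cU$, such that
\begin{equation}\label{eq:approx}
 \pi(x)Z_n-Z_n\gamma(x)\to0\quad\text{and}\quad
 (\one\otimes x')Z_n-Z_n(\one\otimes x')\to0
\end{equation}
strongly for $x\in\cM$ and $x'\in\cM'$. If $\liminf_n\|Q_kZ_n\Xi\|>0$ for
some vector $\Xi$, then there is a non-zero intertwiner from $\rho^{(k)}$ to
$\gamma$.
\end{lem}

\begin{proof}
We identify $\cH_l\otimes\cH$ with the space of square integrable
$\cH$-valued functions on $\{\theta_1<\cdots<\theta_l\}$. For $y\in\cN_k$,
let $\iota(y)$ act on this space as $0$ if $l<k$, and pointwise by
\[ \rho_{s_{\theta_{k+1}}\cdots s_{\theta_l}}\big(y(\theta_1,\ldots,\theta_k)\big)
   \quad\text{if }l\geq k.\]
Then $\iota\colon\cN_k\to B(\tilde\cH)$ is a $*$-homomorphism whose range
commutes with $\one\otimes\cM'$. We have $\iota(\one)=Q_k$, and
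\eqref{eq:pi} shows that $\iota(\rho^{(k)}(x)y)=\pi(x)\iota(y)$. Let $E$ be a
limit point of the maps $Z_n^*\iota(\cdot)Z_n$. By \eqref{eq:approx}, it
takes values in $(\one\otimes\cM')'=B(\cK)\vt\cM$ and is an intertwiner. It
is non-zero because $\langle\Xi,E(\one)\Xi\rangle>0$.
\end{proof}

\section{The Rigidity Theorem}\label{sec:5}

Let $s,\hat s\in\AP$ and suppose that an isomorphism
$\cM_{\hat s}\to\cM_s$ is given. By the uniqueness of the standard form, it
is implemented by a unitary operator that preserves the modular conjugation
and the natural cone. We use it to identify both algebras with $\cM$, acting
on $\cH$. This space then carries two Fock structures, with vacua $\Omega$
and $\hat\Omega$ and a common conjugation $J$. The Connes cocycle
$w_t:=[D\hat\omega:D\omega]_{t/2\pi}$ consists of unitary elements of $\cM$
and satisfies
\begin{equation}\label{eq:cocycle}
 w_{t+r}=w_t\sigma_t(w_r),\qquad\hat\sigma_t=\Ad w_t\circ\sigma_t\ \text{ on }\cM,
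 \qquad\hat U_t=w_t\,Jw_tJ\,U_t
\end{equation}
(\cite[Ch.~VIII, IX]{Ta03}). In Subsection~\ref{subsec:5.1} we compare the
two particle numbers, and in Subsection~\ref{subsec:5.2} the two vacua.
Subsections~\ref{subsec:5.3} and~\ref{subsec:5.4} contain the main theorem
and examples.

\subsection{Particle numbers along the modular flow}\label{subsec:5.1}

\begin{defn}
A bounded set $A\subseteq\cH$ is {\it $N$-tight} if
$\sup_{\xi\in A}\|1_{[n,\infty)}(N)\xi\|\to0$ for $n\to\infty$.
\end{defn}

Compact sets are $N$-tight. By \eqref{eq:binom}, $O_\eps\xi\to\xi$ for
$\eps\to0$, uniformly on every $N$-tight set.

\begin{lem}\label{lem:long}
Suppose that $\hat U_\R h$ is not $N$-tight for some $h\in\hat\cH_1$. Then,
for every $k\geq1$, there are unital intertwiners from $\rho^{(k)}$ to
$\hat\rho_{\hat s}$ and from $\rho^{(k)}$ to $\hat\rho^{(1)}$.
\end{lem}

\begin{proof}
{\bf Step 1:} Choose $c>0$ and $t_n$ with
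$\|1_{[n,\infty)}(N)\hat U_{t_n}h\|\geq c$. Then $|t_n|\to\infty$, and after
passing to a subsequence we have $\hat s_{t_n}\to f\in\hat\Sigma_1$. We apply
Proposition~\ref{prop:exch} to $\hat s$ and restrict to
$\hat\cH_1\otimes\cH$. This gives an isometry
$X\colon L^2(\R)\otimes\cH\to\cH^\cU$ with
\[ xX=X\gamma(x),\qquad x'X=X(\one\otimes x'),\qquad
   X(h\otimes\hat\Omega)=(\hat U_{t_n}h)_n,\]
where $\gamma(x)\in L^\infty(\R)\vt\cM$ is the function
$\theta\mapsto\hat\rho_{f_\theta}(x)$. Put
$Z_m:=O_{1/m}X\colon L^2(\R)\otimes\cH\to\tilde\cH^\cU$, where the double is
the one associated to $s$.

For $x\in\cM$, let $b_m$ be the compression to $\cH$ of
$|\alpha_{-1/m}(\pi(x))-\pi(x)|^2$. By Lemma~\ref{lem:double}, this is a
bounded sequence in $\cM$, and it tends to $0$ weakly. As $\gamma$ is normal,
\[ \|(\pi(x)Z_m-Z_m\gamma(x))\Xi\|^2=\langle X\Xi,b_mX\Xi\rangle
   =\langle\Xi,\gamma(b_m)\Xi\rangle\to0 .\]
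The same argument, with compressions in $\cM'$, proves the second half of
\eqref{eq:approx}. For fixed $\eps\in(0,1]$, the inner sum in
\eqref{eq:binom} tends to $1$ as $n\to\infty$. Hence
$\|Q_kZ_m(h\otimes\hat\Omega)\|\geq c$ for every $m$. Lemma~\ref{lem:inter}
provides a non-zero intertwiner $E_0\colon\cN_k\to B(L^2(\R))\vt\cM$ from
$\rho^{(k)}$ to $\gamma$.

\noindent{\bf Step 2:} Next we localize $E_0$ at one rapidity. Let
$(\lambda_j)_{j\geq1}$ enumerate $\mathbb Q$. Since $e_\lambda\otimes\one$
commutes with $\gamma(\cM)$, the map
\[ E_1:=\sum_j2^{-j}\Ad(e_{\lambda_j}\otimes\one)\circ E_0\]
is an intertwiner. The support projection $p\neq0$ of $E_1(\one)$ is the
supremum of the supports of the summands. So it commutes with
$e_\lambda\otimes\one$ for $\lambda\in\mathbb Q$, and
$p\in L^\infty(\R)\vt\cM$. The operators $a_n:=(E_1(\one)+1/n)^{-1/2}$
commute with $\gamma(\cM)$. A limit point $E_2$ of the cp contractions
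$a_nE_1(\cdot)a_n$ is therefore an intertwiner with $E_2(\one)=p$.

Let $\tau$ be a Lebesgue point of $\theta\mapsto\omega(p(\theta))$ at which
this function is positive, and put
$I_n\xi:=\sqrt n\,1_{[\tau,\tau+1/n]}\otimes\xi$. The strong continuity of
$\theta\mapsto\hat\rho_{f_\theta}(x)$ implies that
$\gamma(x)I_n-I_n\hat\rho_{f_\tau}(x)\to0$ strongly. Thus a limit point $E$
of $I_n^*E_2(\cdot)I_n$ is an intertwiner from $\rho^{(k)}$ to
$\hat\rho_{f_\tau}$, and $\omega(E(\one))>0$. By Corollary~\ref{cor:irr},
$E(\one)$ is a scalar, so that we may normalize $E$ to be unital.

\noindent{\bf Step 3:} Let $\Lambda$ be the set of all $g\in\hat\Sigma_1$ for
which there is a ucp map $E\colon\cN_k\to\cM$ with
$E\circ\rho^{(k)}=\hat\rho_g$. It is non-empty by Step~2, and taking limit
points shows that it is closed. The automorphism $\beta_t$ of $\cN_k$ given by
\[ \beta_t(y)(\theta):=\rho^{(k)}(w_t)(\theta)\;
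   \sigma_t\big(y(\theta_1-t,\ldots,\theta_k-t)\big)\;\rho^{(k)}(w_t)(\theta)^*\]
satisfies $\beta_t\circ\rho^{(k)}=\rho^{(k)}\circ\hat\sigma_t$. If $E$
belongs to $g$, then $\hat\sigma_t\circ E\circ\beta_{-t}$ therefore belongs to
$g_t$. All orbits in $\hat\Sigma_1$ are dense, and so
$\Lambda=\hat\Sigma_1$.

For each $\theta\in\R$ we may thus choose a ucp map $E^\theta$ with
$E^\theta\circ\rho^{(k)}=\hat\rho_{\hat s_\theta}$. The map $E^0$ is the
first intertwiner we need. The second is a limit point of the ucp maps
$\cN_k\to\cN_1$ that send $y$ to the step function
$\theta\mapsto E^{\lfloor n\theta\rfloor/n}(y)$.
\end{proof}

\begin{prop}\label{prop:alt}
All orbits $\hat U_\R h$ with $h\in\hat\cH_1$ are $N$-tight, or all orbits
$U_\R h$ with $h\in\cH_1$ are $\hat N$-tight.
\end{prop}

\begin{proof}
Otherwise Lemma~\ref{lem:long} applies as stated, and also with $s$ and
$\hat s$ exchanged. It yields ucp maps $E\colon\cN_2\to\cN_1$ and
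$\hat E\colon\cN_1\to\cM$ with $E\circ\rho^{(2)}=\hat\rho^{(1)}$ and
$\hat E\circ\hat\rho^{(1)}=\rho_s$. Then $\hat E\circ E$ is a unital
intertwiner from $\rho^{(2)}$ to $\rho_s$, which contradicts
Theorem~\ref{thm:div}.
\end{proof}

\subsection{The Connes cocycle of the two vacua}\label{subsec:5.2}

We shall use the unitary one-parameter groups
\[ Y_t:=w_tU_t\ \text{ on }\cH\qquad\text{and}\qquad
   \tilde Y_t:=\pi(w_t)\tilde U_t\ \text{ on }\tilde\cH .\]
The second extends the first, commutes with $Q_1$, and satisfies
$\tilde Y_t\pi(x)\tilde Y_t^*=\pi(\hat\sigma_t(x))$. By \eqref{eq:cocycle},
$Y_t\hat\Omega=Jw_t^*J\hat\Omega$.

\begin{lem}\label{lem:wtight}
If $\hat U_\R h$ is $N$-tight for every $h\in\hat\cH_1$, then
$\{w_t\Omega:t\in\R\}$ is $N$-tight.
\end{lem}

\begin{proof}
Suppose not, and choose $c>0$ and $t_n$ with
$\|1_{[n^3,\infty)}(N)w_{t_n}\Omega\|\geq c$. We consider the isometries
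\[ Z_n:=\tilde Y_{t_n}^*O_{1/n}\tilde Y_{t_n}|_\cH\colon\cH\to\tilde\cH .\]
From \eqref{eq:binom} we get
\[ \|Q_1Z_n\Omega\|^2=\|Q_1O_{1/n}w_{t_n}\Omega\|^2
   \geq c^2\big(1-\cos(1/n)^{2n^3}\big)\to c^2 .\]
We claim that \eqref{eq:approx} holds for $\cK=\C$ and $\gamma=\id_\cM$.
Lemma~\ref{lem:inter} then yields a non-zero intertwiner from $\rho^{(1)}$ to
$\id_\cM$, which contradicts Theorem~\ref{thm:div} for $l=0$.

As $O_{1/n}$ commutes with $\tilde U$, we have $Z_n=u_nO_{1/n}|_\cH$ with the
unitary elements
$u_n=\tilde\sigma_{-t_n}\big(\pi(w_{t_n})^*\alpha_{1/n}(\pi(w_{t_n}))\big)$ of
$\tilde\cM$. These commute with $\one\otimes\cM'$, and $O_{1/n}\to\one$
strongly. This proves the second half of \eqref{eq:approx}.

Let $\mathcal A$ be the set of all $x\in\cM$ with $\pi(x)Z_n-Z_nx\to0$
strongly. It is a unital subalgebra. By what we have just shown and the
density of $\cM'\hat\Omega$, it suffices to test this convergence on
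$\hat\Omega$. For $x\in\cM$, put $x_n:=\pi(\hat\sigma_{t_n}(x))$ and
$d_n:=\alpha_{-1/n}(x_n)-x_n\in\tilde\cM$. Since $d_n$ commutes with
$\one\otimes Jw_{t_n}^*J$,
\begin{align*}
 \|(\pi(x)Z_n-Z_nx)\hat\Omega\|&=\|d_nY_{t_n}\hat\Omega\|=\|d_n\hat\Omega\|\\
 &\leq\|x\|\,\|(O_{1/n}-\one)\hat\Omega\|
   +\|(O_{1/n}-\one)\hat U_{t_n}x\hat\Omega\| .
\end{align*}
For $x=\hat\phi(h)$ with $h\in\hat\cD$, the right hand side tends to $0$ by
our hypothesis. So $\mathcal A$ contains all field polynomials of the model
$\hat s$. For general $x$, the limit superior of the right hand side is at
most $2\|x\hat\Omega\|$. Hence $\mathcal A$ is closed in $\cM$ for the norm
$\|x\hat\Omega\|$. These field polynomials are dense in this norm, and
therefore $\mathcal A=\cM$.
\end{proof}

The next proof is Popa's malleability argument (\cite{Po07}), applied to the
modular group.

\begin{lem}\label{lem:cob}
If $\{w_t\Omega:t\in\R\}$ is $N$-tight, then
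$\hat\omega=\omega(u^*\cdot u)$ for a unitary $u\in\cM$.
\end{lem}

\begin{proof}
{\bf Step 1:} Every $y\in\tilde\cM$ that commutes with all $\tilde Y_t$ is a
scalar. To see this, put $L_t:=(\one\otimes Jw_tJ)\tilde Y_t$. These unitary
operators preserve each $\cH_k\otimes\cH$. On $\cH$ they coincide with
$\hat U_t$, whose fixed vectors are the multiples of $\hat\Omega$. For
$k\geq1$, let $A$ be multiplication by $\theta_1+\cdots+\theta_k$ on the
first factor of $\cH_k\otimes\cH$. By \eqref{eq:pi}, $L_tAL_t^*=A-kt$. A
fixed vector in $\cH_k\otimes\cH$ has a translation invariant finite spectral
measure for $A$, so it is zero. As $y\hat\Omega$ is fixed by all $L_t$, it is
a multiple of $\hat\Omega$. By Lemma~\ref{lem:double}, $y$ is a scalar.

\noindent{\bf Step 2:} Each family $w^\eps_t:=\alpha_\eps(\pi(w_t))$ is a
cocycle for $\tilde\sigma$. The vectors $w_t^*\Omega=U_tw_{-t}\Omega$ form an
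$N$-tight set. By \eqref{eq:binom}, there is an $m\in\mathbb N$ such that
$\eps:=\pi/2m$ satisfies
\[ \langle\Omega,w^0_t(w^\eps_t)^*\Omega\rangle
   =\langle w_t^*\Omega,O_\eps w_t^*\Omega\rangle\geq\tfrac12
   \qquad\text{for all }t\in\R .\]
Let $v\in\tilde\cM$ be a weak limit point of
$\frac1n\int_0^nw^0_t(w^\eps_t)^*\,dt$. Then $v\neq0$, and the cocycle
identities imply that
\[ w^0_t\,\tilde\sigma_t(v)=v\,w^\eps_t\qquad\text{for }t\in\R .\]
It follows that $vv^*$ and $\alpha_{-\eps}(v^*v)$ commute with all
$\tilde Y_t$. By Step~1, we may rescale $v$ to be unitary. Then the unitary
element $v_1:=v\,\alpha_\eps(v)\cdots\alpha_{(m-1)\eps}(v)$ satisfies
\begin{equation}\label{eq:cohom}
 \pi(w_t)\,\tilde\sigma_t(v_1)=v_1\,w_t^{\pi/2}=v_1(w_t\otimes\one).
\end{equation}

\noindent{\bf Step 3:} Since $v_1$ commutes with $\one\otimes\cM'$ and $J$
commutes with $U_t$, relation \eqref{eq:cohom} gives
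$v_1^*L_tv_1=Y_t\otimes JY_tJ$. This group thus fixes the non-zero vector
$v_1^*\hat\Omega$, which corresponds to a non-zero Hilbert--Schmidt operator
commuting with all $Y_t$. Consequently the $Y_t$ have a common unit
eigenvector $\xi\in\cH$. Conjugation by $Y_t$ induces $\hat\sigma_t$ on $\cM$
and $\sigma_t$ on $\cM'$. The mixing property \eqref{eq:mix} for both vacua
now shows that
\[ \langle\xi,x\xi\rangle=\hat\omega(x)\quad(x\in\cM),\qquad
   \langle\xi,x'\xi\rangle=\langle\Omega,x'\Omega\rangle\quad(x'\in\cM').\]
By the second identity, $x'\Omega\mapsto x'\xi$ extends to an isometry
$u\in\cM$. By the first, $\hat\omega=\omega(u^*\cdot u)$. As $\hat\omega$ is
faithful and vanishes on $\one-uu^*$, the isometry $u$ is unitary.
\end{proof}

\subsection{The main theorem and its consequences}\label{subsec:5.3}

\begin{thm}[Rigidity Theorem]\label{thm:rigid}
Let $s,\hat s\in\AP$ and let $\Theta\colon\cM_{\hat s}\to\cM_s$ be an
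isomorphism of von Neumann algebras. Then $\hat s=s$, and there is a unitary
$u\in\cM_s$ with
\[ \omega(u^*\Theta(x)u)=\hat\omega(x)\qquad\text{for }x\in\cM_{\hat s}.\]
The natural homomorphism $G_{\cM_s}\to\Out(\cM_s)$ is bijective. If $s$ is
not periodic, then
\[ \Out(\cM_s)\cong\R\times\Z/2\Z,\]
where the factors are given by the modular group and by $\Ad(-1)^N$.
\end{thm}

\begin{proof}
We identify the two algebras by $\Theta$. Unitary conjugacy of $\omega$ and
$\hat\omega$ is a symmetric relation. By Proposition~\ref{prop:alt}, we may
therefore assume, in proving it, that the hypothesis of
Lemma~\ref{lem:wtight} holds. Lemmas~\ref{lem:wtight} and~\ref{lem:cob} then
provide $u$. Now $\Ad u^*\circ\Theta$ preserves the vacuum, and
Theorem~\ref{thm:sym}(a) gives $\hat s=s$.

Applied to automorphisms, this shows that $G_{\cM_s}\to\Out(\cM_s)$ is
surjective. It is injective because a unitary element of $\cM_s$ whose inner
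automorphism preserves $\omega$ lies in the centralizer of $\omega$, which is
trivial. The last assertion follows from Theorem~\ref{thm:sym}(b).
\end{proof}

The following corollary compares our models with theories that need not be
integrable.

\begin{cor}\label{cor:qft}
Let $s\in\AP$ be non-periodic.
\begin{itemize}
\item[\rm(a)] Let $T$ be a faithful continuous unitary representation of
$\R^{1,1}$ on $\cH$ that satisfies the spectrum condition and maps the left
wedge into $S_{\cM_s}$. Then, up to conjugation by a boost, $T$ is the
representation of Subsection~\ref{subsec:2.2} for some mass $m>0$. Thus
$(\cM_s,\Omega)$ determines the net of local algebras up to a boost and the
unit of length.
\item[\rm(b)] Consider a Poincar\'e covariant net on $\R^{1,d-1}$, $d\geq3$,
with the spectrum condition, a unique vacuum, faithfully represented
translations and the Bisognano--Wichmann property. Then its wedge algebras
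are not isomorphic to $\cM_s$.
\end{itemize}
\end{cor}

\begin{proof}
(a) The semigroup $S_{\cM_s}$ is closed in the unitary group. So the two
lightlike generators of $T$ lie in $C_\pm(\cM_s)$. By
Theorem~\ref{thm:sym}(c), they are positive multiples of $P_\pm$, and hence of
the form $me^{\mp t}P_\pm=U_t(mP_\pm)U_{-t}$.

(b) Suppose that a wedge algebra $\cN$ is isomorphic to $\cM_s$, and let
$\psi$ be its vacuum state. A vector fixed by the boosts of the wedge is
fixed by the two lightlike translations that they rescale (Mautner's Lemma).
It is then fixed by a timelike one-parameter group and, by the spectrum
condition, by all translations. Therefore the centralizer of $\psi$ is
trivial, and the group of $\psi$-preserving automorphisms embeds into
$\Out(\cN)\cong\R\times\Z/2\Z$. By Connes' Cocycle Theorem, the modular group
of $\psi$ is mapped onto $\R$. Hence the square of any $\psi$-preserving
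automorphism is modular. In particular, a non-zero translation along the
edge of the wedge is represented by the same unitary operator as a boost.
This boost commutes with all translations, so it is trivial. That contradicts
faithfulness.
\end{proof}

\begin{rem}\label{rem:length}
The factors $\cM_s$, $s\in\AP$, are not injective. Otherwise
$\rho_s^{-1}\colon\rho_s(\cM)\to\cM$ would extend to a ucp map on $\cM$, which
Proposition~\ref{prop:div} excludes. By \cite[\S2]{BL04}, the split property
for wedges therefore fails at small distances. This is compatible with what
is known about these models. By Lemma~\ref{lem:mean}, each $s\in\AP$ is
regular in the sense of \cite{Le08,AL17}. For regular $s$ with $s(0)=-1$,
modular nuclearity, and with it the split property and the existence of local
observables, holds above a minimal distance (\cite{AL17}). Nuclearity at all
distances was originally stated in \cite{Le08}, but that statement was later
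corrected to the one just quoted. None of our proofs uses these nuclearity
results.
\end{rem}

\subsection{Some examples}\label{subsec:5.4}

\begin{ex}
For $L>0$ and $0<b\leq\pi/2$, consider
\[ s^{b,L}(\theta):=\prod_{n\in\Z}
   \frac{\sinh(\theta-nL)-i\sin b}{\sinh(\theta-nL)+i\sin b}.\]
The product converges locally uniformly on $\overline{\cS_\pi}$, where every
factor has modulus at most $1$. The substitution $\theta\mapsto\theta+\pi i$
inverts each factor, and $\theta\mapsto-\theta$ takes the $n$-th factor to
the inverse of the $(-n)$-th. This gives \eqref{eq:scat} and
$s^{b,L}(0)=-1$. So $s^{b,L}$ is an $L$-periodic element of $\AP$. It is the
elliptic version of the sinh-Gordon S-matrix studied in \cite{MP00}. Its
zeros in $\cS_\pi$ are $L\Z+ib$ and $L\Z+i(\pi-b)$. By
Theorem~\ref{thm:rigid}, the wedge algebras of these models are pairwise
non-isomorphic: the factor remembers both the period $L$ and the coupling $b$.
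\end{ex}

\begin{ex}
If $L_1/L_2$ is irrational, then $s:=-s^{b_1,L_1}s^{b_2,L_2}$ lies in $\AP$.
It is not periodic, since the set $L_1\Z\cup L_2\Z$ of real parts of its
zeros has no period. So \eqref{eq:main2} and Corollary~\ref{cor:qft} hold for
this model.
\end{ex}

\section{Perspectives}\label{sec:6}

The Rigidity Theorem compares models from the class $\AP$ with each other.
Corollary~\ref{cor:qft}(a) compares them with arbitrary two-dimensional
theories, but it keeps the vacuum fixed. A common generalization would be a
positive answer to the following question.

\begin{prob}
Let $s\in\AP$ be non-periodic. Is every two-dimensional theory with faithful
translations and a unique vacuum whose wedge algebra is isomorphic to $\cM_s$
equivalent to the model with scattering function $s$?
\end{prob}

Almost periodicity was needed to keep the scattering visible at infinite
rapidity. For the sinh-Gordon model the translates $s_t$ converge to $1$
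locally uniformly, and the limiting exchange operator is trivial.

\begin{prob}
Determine $G_{\cM_s}$ and $C_\pm(\cM_s)$ for non-constant scattering
functions with finitely many zeros in $\cS_\pi$.
\end{prob}

Finally, Theorem~\ref{thm:sym} realizes one of the Lie wedges from Neeb's
Structure Theorem intrinsically, namely that of the two-dimensional
Poincar\'e group.

\begin{prob}
Which other $3$-graded Lie wedges arise from the full group $G_\cM$ and the
full sets $C_\pm(\cM)$ of a pair $(\cM,\Omega)$? In particular, can they span
a simple Lie algebra?
\end{prob}

\appendix

\section{Norm estimates for creation operators}

We prove the two estimates \eqref{eq:bound} and \eqref{eq:norm}. Both come
from inserting a Taylor expansion of $s$ into \eqref{eq:zf}.

\begin{lem}\label{lem:bound}
For $s\in\AP$ there is a constant $C$ with
$\|z^\dagger(h)\|\leq C\|h\|_{1,2}$.
\end{lem}

\begin{proof}
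Near $0$ we have $s(\theta)=-1+\sum_{k\geq1}a_k\theta^k$. Choose
$\ell\in(0,\kappa)$ with $\sum_k|a_k|\ell^k\leq\frac12$. Let $I$ be an
interval of length $\ell$ with midpoint $t$, and put
\[ b_n:=\sup\{\|z^\dagger(h)|_{\cH_n}\|^2:h\in L^2(I),\ \|h\|_2\leq1\}\leq n+1 .\]
For unit vectors $h\in L^2(I)$ and $\Psi\in\cH_n$ with $n\geq1$, relation
\eqref{eq:zf} gives
\[ \|z^\dagger(h)\Psi\|^2=1+\iint\overline{h(\eta)}h(\theta)\,s(\theta-\eta)\,
   \langle z(\theta)\Psi,z(\eta)\Psi\rangle\,d\theta\,d\eta .\]
The constant term of $s$ contributes $-\|z(h)\Psi\|^2\leq0$. We expand
$(\theta-\eta)^k=((\theta-t)-(\eta-t))^k$ into $2^k$ monomials. Each of them
contributes $\pm a_k\langle z(h')\Psi,z(h'')\Psi\rangle$ with
$h',h''\in L^2(I)$ and $\|h'\|_2\|h''\|_2\leq(\ell/2)^k$. The modulus of this
term is at most $|a_k|(\ell/2)^kb_{n-1}$. Hence
$b_n\leq1+\frac12b_{n-1}$, and $b_0=1$ leads to $b_n\leq2$ for all $n$. Thus
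$\|z^\dagger(h)\|\leq\sqrt2\,\|h\|_2$ for $h\in L^2(I)$. The assertion follows
by covering each interval $[j,j+1]$ with $\lceil1/\ell\rceil$ intervals of
length $\ell$.
\end{proof}

\begin{lem}\label{lem:norm}
There is a sequence $h^m\in\cD$ with $\|h^m\|_2\to1$, $\|h^m\|_{1,2}\leq2$ and
$\|(h^m)^\sharp\|_{1,2}\leq1/m$ for which \eqref{eq:norm} holds.
\end{lem}

\begin{proof}
Put $\chi^m:=\sqrt m\,1_{[0,1/m]}$. Convolution with a sufficiently narrow
Gaussian yields an entire function $\psi^m\in\cD$ with
$\|\psi^m-\chi^m\|_{1,2}\leq1/m$. Let $h^m:=e_\lambda\psi^m$, where
$\lambda=\lambda(m)$ is so large that
\[ \|(h^m)^\sharp\|_{1,2}=e^{-\pi\lambda}\|(\psi^m)^\sharp\|_{1,2}\leq1/m .\]
For $F\in\Sigma_k$ and $t\in\R$, the function
$u:=F\cdot(e_\lambda\chi^m)_t$ is a unit vector supported in $[t,t+1/m]$. By
Lemma~\ref{lem:bound},
\begin{equation}\label{eq:close}
 \|\phi(Fh^m_t)-z^\dagger(u)\|\leq4C/m .
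\end{equation}

The operators $\phi(Fh^m_t)$ are uniformly bounded. Therefore the elements
$a\in\cB$ satisfying \eqref{eq:norm} form a closed unital subalgebra, and it
suffices to treat $a=\phi(g)$ with $g\in\cD$. Put
\[ u^{[j]}(\theta):=(t-\theta)^ju(\theta),\qquad
   g^{[j]}(\eta):=\frac{s^{(j)}(\eta-t)}{j!}\,g(\eta).\]
For $m>1/\kappa$, we may insert the uniformly convergent series
$s(\eta-\theta)=\sum_j(t-\theta)^js^{(j)}(\eta-t)/j!$ and its complex
conjugate into \eqref{eq:zf}. This gives
\[ z^\dagger(g)z^\dagger(u)=\sum_{j\geq0}z^\dagger(u^{[j]})z^\dagger(g^{[j]}),\qquad
   z(g)z^\dagger(u)=\langle g,u\rangle\one+\sum_{j\geq0}z^\dagger(u^{[j]})z(g^{[j]}).\]
By Cauchy's estimates and Lemma~\ref{lem:bound}, the $j$-th terms have norm
at most $C'(m\kappa)^{-j}\|g\|_{1,2}$, where $C'$ depends only on $s$. We add
the first identity for $g$ and the second for $g^\sharp$. The terms with
$j=0$ combine to $z^\dagger(u)\phi(s_tg)$, so that
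\[ \|\phi(g)z^\dagger(u)-z^\dagger(u)\rho_{s_t}(\phi(g))\|
   \leq|\langle g^\sharp,u\rangle|+O(1/m),\]
where the error term is uniform in $t$. Since
$\langle g^\sharp,u\rangle\to0$ for $t\to\infty$, the assertion follows from
\eqref{eq:close}.
\end{proof}

\end{document}
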